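\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\Fa}{\mathcal{F}}
\newcommand{\Ma}{\mathcal{M}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\title[Unions of curves and restricted projections]{Measure of unions of curves and of restricted projections at the critical dimension}
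\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Simon and Taylor proved that the sum of a planar set of finite length and a piecewise $\mathcal C^2$ curve $\Gamma$ with almost everywhere non-zero curvature has zero area exactly when the set is purely unrectifiable. We prove that
\begin{description}
\item[(a)] if $E\subset\R^2\times(0,\infty)$ has $\sigma$-finite length, then $\bigcup_{(a,r)\in E}(a+r\Gamma)$ has zero area if and only if $E$ is purely unrectifiable;
\item[(b)] the same criterion holds for unions of spheres in $\R^d$;
\item[(c)] for all $1\le m<n$, the Besicovitch--Federer theorem holds for every non-degenerate \emph{one-parameter} family of linear or nonlinear projections $\R^n\to\R^m$.
\end{description}
Items (a) and (b) give the endpoint of the theorems of Wolff and Oberlin on unions of circles and spheres. Item (c) gives the endpoint of the restricted projection theorems. These families are not transversal, and we replace transversality by a rigidity theorem for incompressible flows.
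\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The theme of the paper}
Let $\Gamma$ be a piecewise $\mathcal C^2$ planar curve whose curvature is non-zero almost everywhere, and let $A\subset\R^2$ be a compact set of $\sigma$-finite length. The main theorem of Simon and Taylor \cite{ST} says that $A+\Gamma$ has zero area if and only if $A$ is purely unrectifiable. They view the vertical slices of $A+\Gamma$ as the images of $A$ under a one-parameter family of nonlinear projections $\R^2\to\R$. We consider two questions.
\begin{description}
\item[(Q1)] Does the criterion survive when each copy of $\Gamma$ is dilated by its own factor?
\item[(Q2)] Does it hold for one-parameter families of projections $\R^n\to\R^m$, for all $1\le m<n$?
\end{description}
We answer both affirmatively. The proof in \cite{ST} rests on transversality, which fails as soon as $n\geq3$. For instance, two circles of different radii can be internally tangent.

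Our approach is to regard the curves as trajectories of particles. If they cover a set of positive measure, then near a typical point the particles have nearly constant density, and most points lie on only one trajectory. The proof has two parts.
\begin{itemize}
\item Such a flow is rigid. In the model case its velocity $u$ gives a bounded function $W=u/(u-i)$ with
\[
(X+iY)W=0\qquad\text{and}\qquad (X+iY)(W^2)=XW,
\]
where the vector fields $X,Y$ generate a nilpotent group. By the chain rule, $W$ is constant. We show that this argument is stable under errors that are small only in $L^1$.
\item Iterating the rigidity statement in thinner and thinner tubes produces a Lipschitz graph inside the parameter set.
\end{itemize}

The results are stated in Sections \ref{s:curves} and \ref{s:proj}. In Section \ref{s:reduce} we reduce them to Theorem \ref{t:tool}, whose proof occupies Sections \ref{s:tool}--\ref{s:lemmas}.

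\subsection{History and motivation}
Besicovitch and Federer proved that a set of finite $\Ha^m$ measure is purely $m$-unrectifiable if and only if almost all of its orthogonal projections to $m$-planes are null; see \cite[Chapter 18]{Mat}. Hovila, J\"arvenp\"a\"a, J\"arvenp\"a\"a and Ledrappier \cite{HJJL} extended this to transversal families, and their theorem is the tool used in \cite{ST}. Tasso \cite{Ta} obtained a version for measures, again with all orthogonal projections.

Wolff \cite{W} showed that a union of circles has positive area if the set of center--radius pairs has dimension greater than $1$. Oberlin \cite{O} proved the analogue for spheres. At dimension $1$, rectifiable families are treated in \cite{BBMT,ILPTY}. For unrectifiable families with variable radii, the closest result we know is due to {\L}aba, McDonald and Taylor \cite{LMT}. They prove, with a rate, that the union is null when the centers form a purely unrectifiable self-similar $1$-set and the radius is a $\mathcal C^2$ function of the center with $|\nabla r|\le c<1$.

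The study of projections along a non-degenerate curve of directions was initiated by F\"assler and Orponen \cite{FO}. Gan, Guo and Wang \cite{GGW} established the dimension theorem for all $m<n$. Sets of dimension greater than $m$ have almost all projections of positive measure. This is due to Gan, Guo, Guth, Harris, Maldague and Wang \cite{G6} and Harris \cite{H} for $n=3$, and to Jeon and Oh \cite{JO} in general. These results do not decide the case of $\sigma$-finite $\Ha^m$ measure, which is our subject.

Several ingredients of our proof are borrowed. The use of weak-type estimates to handle equations with errors of small mass comes from De Philippis and Rindler \cite{DR} and, in Carnot groups, from \cite{DMMPR}. Deriving rigidity from a family of conservation laws is familiar from compensated compactness and kinetic formulations; compare \cite{JOP}. The iteration follows De Giorgi's excess decay scheme.

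\subsection{Notation}
\begin{enumerate}
\item $\Le^d$ is Lebesgue measure and $\Ha^m$ is Hausdorff measure. A set $A\subset\R^n$ is \emph{purely $m$-unrectifiable} if $\Ha^m(A\cap f(\R^m))=0$ for every Lipschitz map $f:\R^m\to\R^n$.
\item Integers $1\le m<n$ are fixed. For $p\in\mathcal C^m(J)$ we put $\|p\|_J=\max_{k\le m}\sup_J|p^{(k)}|$, and $\|p\|=\|p\|_{[-1,1]}$.
\item $j_tp=(p^{(m-1)}(t),\dots,p'(t),p(t))\in\R^m$ is the jet of $p$, and $\Lambda_p(t)=(t,j_tp)$ is its \emph{lifted curve}. For $m=1$ this is the graph of $p$.
\item $\Po_k$ is the space of real polynomials of degree less than $k$, and $\pi p\in\Po_m$ is the Taylor polynomial of $p$ at $0$. We identify $\Po_m$ with $\R^m$ by $j_0$.
\end{enumerate}

\section{Main results for unions of curves}\label{s:curves}

\begin{theorem}[Measure of a union of dilates in the critical setting]\label{t:curves}
Let $\Gamma\subset\R^2$ be a piecewise $\mathcal C^2$ curve of positive and finite length whose curvature is non-zero $\Ha^1$-almost everywhere. Let $E\subset\R^2\times(0,\infty)$ be a Borel set of $\sigma$-finite $\Ha^1$ measure. Then
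\[
\Le^2\Big(\bigcup_{(a,r)\in E}(a+r\Gamma)\Big)=0
\]
if and only if $E$ is purely $1$-unrectifiable.
\end{theorem}

The case $E=A\times\{1\}$ is the theorem of Simon and Taylor. Taking for $E$ the graph of a Lipschitz function, we see that the qualitative result of \cite{LMT} holds for every purely unrectifiable set of centers of finite length and every Lipschitz radius function.

\begin{corollary}[Spheres and analytic hypersurfaces]\label{c:hyper}
Let $d\ge2$, and let $E\subset\R^d\times(0,\infty)$ and $A\subset\R^d$ be Borel sets of $\sigma$-finite $\Ha^1$ measure.
\begin{description}
\item[(a)] $\Le^d\big(\bigcup_{(a,r)\in E}(a+rS^{d-1})\big)=0$ if and only if $E$ is purely $1$-unrectifiable.
\item[(b)] Let $M\subset\R^d$ be a connected real-analytic hypersurface such that no non-zero vector is tangent to $M$ at every point. Then $\Le^d(A+M)=0$ if and only if $A$ is purely $1$-unrectifiable.
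\end{description}
\end{corollary}

In (b) the Gaussian curvature may vanish identically. The condition on $M$ is necessary: if $v$ is everywhere tangent to $M$ and $A$ is a segment parallel to $v$, then $A+M$ is null.

\section{Main results for projections}\label{s:proj}

\begin{definition}[Non-degenerate families]
Let $\Omega\subset\R^n$ be open and let $I$ be an open interval. A family $\phi_a(t)=\phi(a,t)$, $(a,t)\in\Omega\times I$, of real functions is \emph{non-degenerate} if $\partial_t^k\phi$ and $\nabla_a\partial_t^k\phi$ are continuous for $0\le k\le n-1$, and the $n\times n$ matrix $(\partial_{a_i}\partial_t^k\phi)$ is everywhere invertible. The associated projections are
\[
\Pi_t:\Omega\to\R^m,\qquad \Pi_t(a)=j_t\phi_a .
\]
\end{definition}

\begin{theorem}[Besicovitch--Federer theorem with one parameter]\label{t:proj}
Let $1\le m<n$, let $\phi$ be non-degenerate, and let $A\subset\Omega$ be a Borel set of $\sigma$-finite $\Ha^m$ measure.
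\begin{description}
\item[(a)] If $A$ is purely $m$-unrectifiable, then $\Le^m(\Pi_t(A))=0$ for almost every $t\in I$.
\item[(b)] Otherwise $\Le^m(\Pi_t(A))>0$ for all but countably many $t\in I$.
\end{description}
\end{theorem}

Part (b) is routine. For $n=2$, part (a) is essentially contained in \cite{HJJL}. The choice $\phi(a,t)=a\cdot\gamma(t)$ gives the following.

\begin{corollary}[Restricted projections at the critical dimension]\label{c:restricted}
Let $\gamma\in\mathcal C^{n-1}(I,\R^n)$ satisfy $\det(\gamma,\gamma',\dots,\gamma^{(n-1)})\ne0$ on $I$. A Borel set $A\subset\R^n$ of $\sigma$-finite $\Ha^m$ measure is purely $m$-unrectifiable if and only if its orthogonal projection to $\operatorname{span}\{\gamma(t),\dots,\gamma^{(m-1)}(t)\}$ is $\Ha^m$-null for almost every $t$.
\end{corollary}

\begin{remark}
The $\sigma$-finiteness assumption cannot be dropped. If $K\subset(0,\infty)$ is a null Cantor set of dimension close to $1$, then $K^n$ is purely $m$-unrectifiable and has dimension greater than $m$, so the theorems of \cite{W,JO} apply to it.
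\end{remark}

\begin{remark}
One natural case remains open here. Let $\Gamma\subset\R^d$, $d\ge3$, be a smooth curve whose first $d$ derivatives are linearly independent, as in \cite{HKLO}. We do not know whether $\Le^d(A+\Gamma)=0$ for every purely $(d-1)$-unrectifiable set $A$ of finite $\Ha^{d-1}$ measure. Corollary \ref{c:restricted} with $m=n-1$ is the linearized form of this statement. Our proof uses that the tangents of all lifted curves through a point lie in one $2$-plane, and this fails for the translates of $\Gamma$.
\end{remark}

\section{Proof of the main results}\label{s:reduce}

\subsection{The main tool}
All of the results above follow from one statement.

\begin{theorem}[Locally polynomial families]\label{t:tool}
There is $\omega=\omega(m,n)>0$ with the following property. Let $A\subset\R^n$ be compact with $\Ha^m(A)<\infty$, and let $I$ be a compact interval. Suppose that the functions $\phi_a\in\mathcal C^m(I)$, $a\in A$, satisfy, for all $a,b\in A$ and every interval $J\subset I$ of positive length,
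\begin{description}
\item[(H1)] $C_J^{-1}|a-b|\le\|\phi_a-\phi_b\|_J\le C_J|a-b|$, with $C_J$ independent of $a,b$;
\item[(H2)] $\sup_J|(\phi_a-\phi_b)^{(m)}-P|\le\omega\|\phi_a-\phi_b\|_J$ for some $P\in\Po_{n-m}$.
\end{description}
If $A$ is purely $m$-unrectifiable, then $\bigcup_{a\in A}\Lambda_{\phi_a}(I)$ is $\Le^{1+m}$-null.
\end{theorem}

A Borel set of $\sigma$-finite $\Ha^m$ measure is a countable union of compact sets of finite measure together with an $\Ha^m$-null set. The null set has null image under each of the locally Lipschitz maps below. So, in proving that a set is null, we may assume that the parameter set is compact of finite measure, and we may work locally. The unions and images we consider are analytic sets, so Fubini's theorem applies to them.

\subsection{Proof of Theorem \ref{t:proj}}
For (a) we check \textbf{(H1)} and \textbf{(H2)} near a point $(a_0,t_0)$. Let $p=\phi_a-\phi_b$ and $\omega'>0$. On a small enough neighborhood,
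\[
\sum_{k<n}|p^{(k)}(t)|\sim|a-b|\qquad\text{and}\qquad \operatorname{osc}p^{(n-1)}\le\omega'|a-b|,
\]
with implicit constants independent of $\omega'$. Let $T\in\Po_n$ be the Taylor polynomial of $p$ at a point of $J$, where $|J|\le1$. Then $\|p-T\|_J\le\omega'|J|^{n-1-m}|a-b|$, while Markov's inequality gives $\|T\|_J\gtrsim|J|^{n-1-m}|a-b|$. For small $\omega'$ this yields \textbf{(H1)}, and \textbf{(H2)} with $P=T^{(m)}$. Now apply Theorem \ref{t:tool} and Fubini's theorem.

For (b), the set $A$ meets a $\mathcal C^1$ submanifold of dimension $m$ in positive measure. Let $a$ be a density point of the intersection and $V$ the tangent space there. If $D\Pi_t(a)|_V$ is invertible, then $\Le^m(\Pi_t(A))>0$. The determinant of this map is, up to a constant factor, the Wronskian of a basis of $\{v\cdot\nabla_a\phi(a,\cdot):v\in V\}$. Given $t_0$, non-degeneracy lets us choose the basis with distinct orders of vanishing $d_1<\dots<d_m<n$ at $t_0$. The Wronskian is then asymptotic to a non-zero multiple of $(t-t_0)^{\sum d_i-\binom m2}$. Hence its zeros are isolated. \qed

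\subsection{Proof of Theorem \ref{t:curves}}
Let $Z$ be the null set of arc-length parameters at which the curvature is zero or undefined. If $\Ha^1(E)<\infty$, then $\Ha^2(E\times Z)=0$ by \cite[2.10.45]{Fed}. So, as in \cite{ST}, these parameters contribute a null set to the union. The rest of $\Gamma$ is covered by countably many arcs, each of which is, after a rotation, the graph of a $\mathcal C^2$ function $\gamma$ with $\gamma''\neq0$.

The copy of such an arc with parameter $\mathbf a=(a_1,a_2,r)$ is the graph of
\[
\phi_{\mathbf a}(t)=a_2+r\gamma(s_{\mathbf a}(t)),\qquad s_{\mathbf a}(t)=(t-a_1)/r .
\]
Localize $\mathbf a$ and $t$ so that $s_{\mathbf a}(t)$ stays near some $s_0$. For $p=\phi_{\mathbf a}-\phi_{\mathbf b}$, the mean value theorem gives
\[
p'(t)=\gamma''(s)\,\big(s_{\mathbf a}(t)-s_{\mathbf b}(t)\big)\quad\text{for some $s$ near $s_0$}.
\]
Since $s_{\mathbf a}-s_{\mathbf b}$ is affine, \textbf{(H2)} holds with $m=1$, $n=3$ and $P=\gamma''(s_0)(s_{\mathbf a}-s_{\mathbf b})$. The same formula shows that $\sup_J|p'|$ controls the differences of the first and third parameters, and then $p$ controls the difference of the second. This gives \textbf{(H1)}. By Theorem \ref{t:tool}, the union is null when $E$ is purely unrectifiable.

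Conversely, let $\mathbf a$ be a density point of $E$ on a $\mathcal C^1$ curve, with tangent vector $v\ne0$. Then
\[
v\cdot\nabla_{\mathbf a}\phi=v_2-v_1\gamma'(s)+v_3(\gamma(s)-s\gamma'(s)),\qquad s=s_{\mathbf a}(t).
\]
Its derivative in $s$ is $-\gamma''(s)(v_1+sv_3)$, so it is non-zero on a non-empty open set of $t$. For those $t$ the vertical slice of the union has positive length. \qed

\subsection{Proof of Corollary \ref{c:hyper}}
In both cases the surfaces are locally graphs of analytic functions $\phi(a,\cdot)$ over a ball $V\subset\R^{d-1}$, where $a\in\R^n$ and $n=d+1$ or $n=d$. The functions $\partial_{a_i}\phi(a,\cdot)$ are linearly independent. For spheres this is a direct computation, and for $M$ it follows from the hypothesis and analyticity. Write $A$ for the parameter set in either case.

Fix $a_0$ and choose $n$ points of $V$ at which these functions form an invertible matrix. Along a polynomial curve in $V$ passing close to these points the functions remain independent, so their Wronskian is non-zero somewhere. Thus there is a polynomial curve $c$ with $c(0)=0$ such that the Wronskian $w(a,x)$ at $t=0$ of the functions $t\mapsto\partial_{a_i}\phi(a,x+c(t))$ is not identically zero in $x$, for $a$ near $a_0$. Restrict $A$ to such $a$. By analyticity and Fubini's theorem, $\Ha^1\{a\in A:w(a,x)=0\}=0$ for almost every $x$.

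Cover $\{w\ne0\}$ by countably many open products $\Omega'\times V'$ such that, for all $x\in V'$, the family $\phi(a,x+c(t))$ is non-degenerate for $a\in\Omega'$ and $t$ in a fixed interval around $0$. Apply Theorem \ref{t:proj} with $m=1$ for each $x$, and use Fubini's theorem in $(x,t)$. If $A$ is purely unrectifiable, we find that $\phi(A\cap\Omega',x)$ is null for almost every $x\in V'$, so the union is null. Otherwise choose $a_0$ so that $A$ fails to be purely unrectifiable in every neighborhood of $a_0$. Part (b) of the theorem then gives slices of positive length for a set of $x$ of positive measure. \qed

\section{Proof of Theorem \ref{t:tool}}\label{s:tool}

In Section \ref{ss:prep} we define flows and state the excess decay estimate, whose proof is delayed to Section \ref{s:decay}. In Section \ref{ss:rigid} we deduce that limits of flows are flat. In Section \ref{ss:graph} we construct the Lipschitz graph. From now on $C,c>0$ depend only on $m$ and $n$, unless stated otherwise.

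\subsection{Preparation}\label{ss:prep}
Write $z=(t,y)\in\R^{1+m}$ and $\Le=\Le^{1+m}$, and put
\[
X=\partial_t+\sum_{k=1}^{m-1}y_k\partial_{y_{k+1}},\qquad Y=\partial_{y_1},\qquad L=X+iY .
\]
The curve $\Lambda_p$ has velocity $X+p^{(m)}Y$. The fields $X,Y$ are left invariant for, and generate, the Carnot group with law
\[
(t,y)(t',y')=(t+t',e^{t'S}y+y'),\qquad Sy=(0,y_1,\dots,y_{m-1}).
\]
Its dilations are $(t,y_k)\mapsto(rt,r^ky_k)$, and its homogeneous dimension is $Q=1+m(m+1)/2$. Set
\[
B_r=\{|t|<r,\ |y_k|<r^k\text{ for all }k\},\qquad B=B_1 .
\]
The sets $z_0B_r$ are comparable to the balls of a doubling metric, so Lebesgue's differentiation theorem holds for them.

We also use the coordinates $(t,x)\in\R\times\Po_m$ defined by $y=j_tx$. In these coordinates $X=\partial_t$, and $Y$ is the derivative in the direction of the polynomial $Y_t=(\,\cdot-t)^{m-1}/(m-1)!$. Any $m$ distinct values of $t$ give a basis $\{Y_t\}$ of $\Po_m$.

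Let $\nu$ be a finite Borel measure on $\mathcal C^m[-1,1]$. For a function $g(p,t)$, let $[g]$ denote the image of $g\,d\nu\,dt$ under $(p,t)\mapsto\Lambda_p(t)$, and let $\rho=[1]$. If $g$ is $\mathcal C^1$ in $t$, integration by parts along each curve gives
\begin{equation}\label{e:transport}
X[g]+Y[p^{(m)}g]=[\partial_tg].
\end{equation}
We use this identity locally, and only when the three measures are finite.

\begin{definition}[Flows and their excess]
An \emph{$\eps$-flow} consists of such a measure $\nu$, a Borel set $G\subset B$ and a Borel function $u:B\to\R$ such that
\begin{description}
\item[(F1)] for every $p\in\spt\nu$ and every interval $J\subset[-1,1]$ there is $P\in\Po_{n-m}$ with $\sup_J|p^{(m)}-P|\le\eps(1+\|p\|_J)$;
\item[(F2)] $p^{(m)}(t)=u(\Lambda_p(t))$ whenever $p\in\spt\nu$ and $\Lambda_p(t)\in G$;
\item[(F3)] the measure $\lambda=|\rho-\Le|+\Le|_{B\setminus G}$ satisfies $\lambda(B)\le\eps$.
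\end{description}
Its \emph{excess} is $\Ex(\nu)=\int_B\min(u^2,1)\,dz$.
\end{definition}

We need two changes of variables. In both, $G$ is transported along with the curves, and $\nu$ is multiplied by the constant that makes $\Le$ correspond to $\Le$.
\begin{itemize}
\item The \emph{blow-up} around a curve $q$, at time $t_0$ and scale $\ell\le1$, replaces $p$ by $\ell^{-m}(p-q)(t_0+\ell\,\cdot)$ and $u$ by $u-q^{(m)}$. It maps the region $\{|t-t_0|<\ell,\ |y_k-q^{(m-k)}(t)|<\ell^k\}$ onto $B$. If this region lies in $B$ and $q\in\Po_{m+1}$, an $\eps$-flow becomes a $C'\eps$-flow, where $C'$ depends on $\ell$ and on a bound for $\|q\|$.
\item The \emph{tube rescaling} $\nu_{q,r}$ replaces $p$ by $(p-q)/r$ and $u$ by $(u-q^{(m)})/r$. It maps the tube $T(q,r)=\{|t|<1,\ |y-j_tq|_\infty<r\}$ onto $B$, and it multiplies $\nu$ and $\lambda$ by $r^{-m}$.
\end{itemize}

Let $r\in\{1,\frac12\}$. A \emph{visit} of $p$ to $B_r$ is a component $J$ of $\{t:\Lambda_p(t)\in B_r\}$ on which $\Lambda_p$ meets $B_{r/2}$. For a visit, put $V=\sup_J|p^{(m)}|$, and let $P$ be the orthogonal projection of $p^{(m)}$ to $\Po_{n-m}$ in $L^2(J)$. The visit is \emph{slow} if $V\le1$ and \emph{fast} otherwise.

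\begin{lemma}[Visits]\label{l:visits}
If $\eps$ is small, then every visit of a curve of an $\eps$-flow has the following properties.
\begin{description}
\item[(i)] $|J|\max(1,V)\ge c$ and $\sup_J|p^{(m)}-P|\le C\eps\max(1,V)$.
\item[(ii)] If it is fast, then $|p^{(m)}|\ge\frac14$ on a subset of $J$ of measure $c|J|$, and $|\{t\in J:|P|\le\tau V\}|\le C\tau^{1/n}|J|$ for all $\tau>0$.
\item[(iii)] If it is slow, then $\|p\|\le C$ and $\sup_J|P^{(k)}|^2\le C\int_J|p^{(m)}|^2+C\eps^2$ for all $k$.
\end{description}
\end{lemma}

\begin{proof}
The curve travels from $B_{r/2}$ to $\partial B_r$ at speed at most $C\max(1,V)$, and $\|p\|_J\le\max(1,V)$. Together with \textbf{(F1)} this gives (i). Part (ii) follows from (i) and the inequalities of Markov and Remez. In (iii) we have $|J|\ge c$, and all norms on $\Po_{n-m}$ are equivalent. This gives the second bound. Applying \textbf{(F1)} on $[-1,1]$, it also gives $\|p\|\le C(1+\eps\|p\|)$.
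\end{proof}

\begin{proposition}[Excess decay]\label{p:decay}
There are $e_0,\theta\in(0,\frac14)$ with the following property. If $0<e\le e_0$ and $\nu$ is an $e^2$-flow with $\Ex(\nu)\le e$, then for some $|\kappa|\le C\sqrt e$ the blow-up around $\kappa t^m/m!$, at time $0$ and scale $\theta$, has excess at most $e/4$.
\end{proposition}

\subsection{Limits of flows are flat}\label{ss:rigid}

\begin{proposition}[Rigidity]\label{p:rigid}
There is $\sigma\in(0,1)$ such that the following holds for all small $e>0$. Let $\nu_j$ be $\eps_j$-flows with $\eps_j\to0$ and $\Ex(\nu_j)\le e$. Then there is $q_*\in\Po_n$ with $\pi q_*=0$ and $\|q_*\|\le C\sqrt e$ such that, along a subsequence, $\nu_j$ converges to Lebesgue measure on the plane $q_*+\Po_m$ when tested against bounded continuous functions vanishing outside $\{\|p\|<\sigma\}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: the velocities converge.}
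Fix $\ell_0$ with $z_0B_{\ell_0}\subset B$ for all $z_0\in B_{1/2}$. Given $z_0=(t_0,j_{t_0}x)\in B_{1/2}$ with $x\in\Po_m$, blow up around $x$ at time $t_0$ and scale $\ell_0$. For fixed $k$ and large $j$, we can then apply Proposition \ref{p:decay} $k$ times. The result is a blow-up at scale $\ell_k=\ell_0\theta^k$ around $x+\kappa(t-t_0)^m/m!$, where $|\kappa|\le\delta:=C\sqrt e$. Its region contains $z_0B_{\ell_k/2}$. Therefore
\[
\ell_k^{-Q}\int_{z_0B_{\ell_k/2}}\min(|u_j-\kappa|^2,1)\,dz\le C4^{-k},
\]
with $\kappa$ depending on $z_0$, $j$ and $k$. Pass to a subsequence along which $u_j$ generates a Young measure with values in $[-\infty,\infty]$. Let $j\to\infty$ and then $k\to\infty$. At each of its Lebesgue points, the Young measure is a point mass in $[-\delta,\delta]$. So $u_j\to U$ in measure on $B_{1/2}$, where $|U|\le\delta$.

\smallskip\noindent
\textbf{Step 2: the curves converge.}
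By Step 1, \textbf{(F2)}, \textbf{(F3)} and Lemma \ref{l:visits}(ii), the total $\nu_j\times dt$ measure of the fast visits to $B_{1/2}$ tends to $0$. Restrict $\nu_j$ to the curves that meet $B_{1/4}$ and satisfy $\|p\|\le C$, with $C\ge1$ as in Lemma \ref{l:visits}(iii). This changes $\rho_j$ on $B_{1/4}$ by a measure of mass $o(1)$.

The remaining curves spend time at least $c$ in $B_{1/2}$, so their total mass is bounded. By \textbf{(F1)} they lie within $C\eps_j$ of a bounded subset of $\Po_n$. Along a subsequence, the restricted measures therefore converge weakly to a compactly supported measure $\nu$ on $\Po_n$. For this limit, $\rho=\Le$ on $B_{1/4}$, and $p^{(m)}(t)=U(\Lambda_p(t))$ for almost every $(p,t)$ with $\Lambda_p(t)\in B_{1/4}$.

\smallskip\noindent
\textbf{Step 3: one curve passes through each point.}
If $p\in\spt\nu$ meets $B_{1/8}$, then $|p^{(m)}|\le\delta$ on an interval of length $c$. Hence $|p^{(m+k)}|\le C\delta$ on $[-1,1]$ for all $k\geq 0$. Let $U_k$ be the density of $[p^{(m+k)}]$ on $B_{1/8}$. Then $U_0=U$, $U_{n-m}=0$ and $|U_k|\le C\delta$. By \eqref{e:transport},
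\[
YU_0=0,\qquad XU_k+Y(U_0U_k)=U_{k+1}.
\]
The commutator $[Y,X]$ commutes with $Y$, so induction gives $Y^{k+1}U_k=0$. Thus $U_k$ is a polynomial of degree at most $k$ in $y_1$, and
\begin{equation}\label{e:YU}
|YU_k|\le C\delta,\qquad XU_k=U_{k+1}-U_0YU_k .
\end{equation}

A function with bounded $X$ and $Y$ derivatives is continuous. So $U_k$ is continuous, and so are its coefficients as a polynomial in $y_1$. Hence $YU_k$ and $XU_k$ are continuous too. Mollification on the left in the group commutes with $X$ and $Y$, which shows that the chain rule holds for $U_k$ along lifted curves.

By continuity, $p^{(m)}(t)=U_0(\Lambda_p(t))$ whenever $p\in\spt\nu$ and $\Lambda_p(t)\in B_{1/8}$. Differentiating and using \eqref{e:YU}, we get
\begin{equation}\label{e:determined}
p^{(m+k)}(t)=U_k(\Lambda_p(t))\qquad\text{for all }k.
\end{equation}
So at most one curve of $\spt\nu$ passes through each point of $B_{1/8}$. At least one does, because these curves form a closed set that carries $\rho$. In particular, for each small $x\in\Po_m$ there is a unique $x+H(x)\in\spt\nu$ with $\pi H(x)=0$, and $\|H(x)\|\le C\delta$.

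\smallskip\noindent
\textbf{Step 4: $H$ is Lipschitz.}
Fix distinct times $t_1,\dots,t_m\in(-\frac1{16},\frac1{16})$. For $p\in\spt\nu$ of small norm and small $s$, let $\tilde p\in\spt\nu$ be the curve through the point obtained from $\Lambda_p(t_i)$ by adding $s$ to $y_1$. By \eqref{e:YU} and \eqref{e:determined},
\[
\|\tilde p-p-sY_{t_i}\|\le C\delta|s| .
\]
Let $x,x'$ lie in a small fixed ball around $0$ in $\Po_m$. Write $x'-x=\sum s_iY_{t_i}$, and make the $m$ corresponding moves starting from $x+H(x)$. We arrive at $x''+H(x'')$, where
\[
\|x''-x'\|+\|H(x'')-H(x)\|\le C\delta\|x-x'\|.
\]
Repeat this from $x''$, and so on. Since $\spt\nu$ is closed and $\delta$ is small, we obtain $\|H(x')-H(x)\|\le C\delta\|x-x'\|$ on that ball.

\smallskip\noindent
\textbf{Step 5: $H$ is constant.}
For every small $t$, the image of $\nu$ under $j_t$ is $\Le^m$ on the cross-section of $B_{1/4}$. This holds for almost every $t$ by Step 2, and then for all $t$ by continuity. Taking $t=0$, we see that $\nu$ is the image of $\Le^m$ under $x\mapsto x+H(x)$ over our ball. For other small $t$, the Lipschitz map $x\mapsto j_t(x+H(x))$ is then injective and measure preserving. Its Jacobian is therefore $\pm1$ almost everywhere.

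Up to sign, this Jacobian is the Wronskian at $t$ of a basis of the tangent space $(\mathrm{Id}+DH(x))\Po_m\subset\Po_n$. So for almost every $x$ the Wronskian is a constant polynomial. A space of polynomials having a basis of degrees $d_1<\dots<d_m$ has a Wronskian of degree exactly $\sum d_i-\binom m2$. Hence the tangent space is $\Po_m$, and $DH=0$ almost everywhere. We take $q_*=H(0)$, and $\sigma$ so small that every $p$ with $\|p\|<\sigma$ lies over our ball and meets $B_{1/8}$.
\end{proof}

Let $2b$ be the measure of the unit ball of $(\Po_m,\|\cdot\|)$. Call a curve $q$ \emph{heavy at scale $s$} if $\nu\{p:\|p-q\|<s\}>bs^m$. This notion is invariant under tube rescaling.

\begin{corollary}[One step of the iteration]\label{c:step}
There is $\vartheta\in(0,\frac12)$ such that for every small $\eta>0$ there are $e_1,\eps_1>0$ with the following property. For each $\eps_1$-flow $\nu$ with $\Ex(\nu)\le e_1$ there is $q_*$ with $\pi q_*=0$ and $\|q_*\|\le\eta$ such that
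\begin{description}
\item[(a)] for every $x\in\Po_m$ with $\|x\|\le\sigma/4$, some $q\in\spt\nu$ is heavy at scale $\eta\vartheta$ and satisfies
\[
\|q-q_*-x\|\le\eta\vartheta,\qquad T(q,\vartheta)\subset B,\qquad \Ex(\nu_{q,\vartheta})\le e_1;
\]
\item[(b)] every $q$ with $\|q\|\le\sigma/2$ that is heavy at scale $\eta\vartheta$ lies within $2\eta\vartheta$ of $q_*+\Po_m$.
\end{description}
\end{corollary}

\begin{proof}
Choose $e_1$ so that Proposition \ref{p:rigid} applies and gives $\|q_*\|\le\eta$. Choose $\vartheta$ so that, whenever $\|x\|\le\sigma/4$ and $\|q_*\|\le\sigma/12$, the tube $T(q_*+x,2\vartheta)$ lies in $B$, and each curve of $q_*+\Po_m$ that meets it has norm less than $\sigma/2$.

Suppose there are counterexamples $\nu_j$ with $\eps_j\to0$, and take the subsequence and the $q_*$ given by Proposition \ref{p:rigid}. Then (b) holds for large $j$, because
\[
\nu_j\{p:\|p\|\le3\sigma/4,\ \operatorname{dist}(p,q_*+\Po_m)\ge\eta\vartheta\}\to0 .
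\]
So (a) fails at points $x_j$, and we may assume that $x_j\to x$. Choose $q_j\in\spt\nu_j$ converging to $q_*+x$. These curves are eventually heavy. In the limit, the curves of norm less than $\sigma$ account for all of Lebesgue measure on $T(q_*+x,2\vartheta)$, and they have velocity $q_*^{(m)}$. By \textbf{(F3)}, the other curves contribute mass $o(1)$ to this tube. Hence $u_j\to q_*^{(m)}$ in measure there, and $\Ex((\nu_j)_{q_j,\vartheta})\to0$. This is a contradiction.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{t:tool}}\label{ss:graph}
Fix a small $\eta=\eta(m,n)$, as required below, and set $\omega=\eps_1$. Suppose that the lifted curves cover a set of positive measure. We show that $A$ is not purely $m$-unrectifiable.

\smallskip\noindent
\textbf{The initial flow.}
The maps $a\mapsto j_t\phi_a$ are uniformly Lipschitz and $\Ha^m(A)<\infty$. By Eilenberg's inequality \cite[Theorem 7.7]{Mat}, almost every point lies on finitely many curves. After intersecting $A$ with a suitable closed ball, we may assume that the Borel set $G$ of points lying on exactly one curve has positive measure. On $G$ define $u$ by \textbf{(F2)}, and put $u=0$ elsewhere.

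Let $\nu$ be the image of $\Ha^m|_A$ under $a\mapsto\phi_a$. The Lipschitz bound shows that, on $G$, the measure $\rho$ dominates a positive multiple of $\Le$. With respect to the sets $z_0B_\ell$, almost every $z_0=(t_0,y_0)\in G$ is a density point of $G$ and a Lebesgue point of $u$, and satisfies
\[
|\rho-\rho_0\Le|(z_0B_\ell)=o(\ell^Q)\quad\text{for some }\rho_0>0 .
\]
Fix such a point, divide $\nu$ by $\rho_0$, and blow up at time $t_0$ and scale $\ell$ around the curve through $z_0$. The region of the blow-up lies in $z_0B_{C'\ell}$ with $C'$ independent of $\ell$. So the new flow has $\lambda(B)\to0$ and $\Ex\to0$ as $\ell\to0$.

Fix a small $\ell$ and let $\Fa$ be the family of all rescaled curves. It contains $0$ and $\spt\nu$. By \textbf{(H1)} it is a bi-Lipschitz image of $A$, and its differences still satisfy \textbf{(H2)}. Consequently $\nu_{q,r}$ is an $\eps_1$-flow whenever
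\begin{equation}\label{e:clean}
q\in\Fa,\qquad T(q,r)\subset B,\qquad \lambda(T(q,r))\le\eps_1r^m .
\end{equation}

\smallskip\noindent
\textbf{The iteration.}
Put $r_k=\vartheta^k$. For each $x\in\Po_m$ with $\|x\|\le\eta$ we define curves $q_k=q_k(x)\in\Fa$, starting from $q_0=0$, such that
\[
\|\pi q_k-x\|\le C\eta r_k,\qquad T(q_k,r_k)\subset B,\qquad \Ex(\nu_{q_k,r_k})\le e_1 .
\]
If \eqref{e:clean} fails for $(q_k,r_k)$, we say that $x$ \emph{stops} at step $k$. Otherwise we apply Corollary \ref{c:step}(a) to $\nu_{q_k,r_k}$ and the point $(x-\pi q_k)/r_k$, and undo the rescaling to obtain $q_{k+1}$. This curve has the three properties above, is heavy at scale $\eta r_{k+1}$, and satisfies
\begin{equation}\label{e:increment}
\|q_{k+1}-q_k\|\le C\eta r_k .
\end{equation}

We claim that if $q_k(x)$ and $q_k(x')$ are defined, and either $k=0$ or $\|x-x'\|\le\sigma r_{k-1}/4$, then
\begin{equation}\label{e:consistent}
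\|q_k(x)-q_k(x')-(x-x')\|\le C\eta r_k .
\end{equation}
This is clear for $k=0$. Assume it for $k$, and let $\|x-x'\|\le\sigma r_k/4$. For small $\eta$, \eqref{e:increment} and \eqref{e:consistent} give $\|q_{k+1}(x')-q_k(x)\|\le\sigma r_k/2$. Apply Corollary \ref{c:step}(b) to $\nu_{q_k(x),r_k}$. It shows that $q_{k+1}(x')$ lies within $2\eta r_{k+1}$ of the translate of $\Po_m$ used to choose $q_{k+1}(x)$. So $q_{k+1}(x)-q_{k+1}(x')$ is within $3\eta r_{k+1}$ of $\Po_m$, and its image under $\pi$ is within $C\eta r_{k+1}$ of $x-x'$. This proves \eqref{e:consistent} for $k+1$, with a constant that does not depend on the previous step.

Now let $x,x',k,k'$ be arbitrary. Apply \eqref{e:consistent} at the last index $i\le\min(k,k')$ for which its hypothesis holds, and then sum \eqref{e:increment}. Either $i=\min(k,k')$ or $r_i<4\|x-x'\|/\sigma$. In both cases
\begin{equation}\label{e:global}
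\|q_k(x)-q_{k'}(x')-(x-x')\|\le C\eta\,(\|x-x'\|+r_k+r_{k'}).
\end{equation}

\smallskip\noindent
\textbf{Few points stop.}
We have $|j_t(x-x')|_\infty\ge c\|x-x'\|$ for $|t|\le1$. So for small $\eta$, \eqref{e:global} shows that $T(q_k(x),r_k)$ and $T(q_{k'}(x'),r_{k'})$ are disjoint once $\|x-x'\|\ge C_0(r_k+r_{k'})$, for a constant $C_0$. To each $x$ that stops at step $k$ assign the ball in $\Po_m$ with center $x$ and radius $C_0r_k$. Its tube has $\lambda$-measure greater than $\eps_1r_k^m$. By the $5r$ covering lemma, the points that stop have outer measure at most $C\lambda(B)/\eps_1$.

If $\ell$ was chosen small enough, the set $\Sigma$ of points that never stop has positive outer measure. On $\Sigma$, the curves $q_k(x)$ converge to some $q(x)\in\Fa$. The map $q$ is Lipschitz by \eqref{e:global}, and $\pi q(x)=x$. Thus $\Fa$, and hence $A$, contains a bi-Lipschitz copy of $\Sigma$. \qed

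\section{Proof of Proposition \ref{p:decay}}\label{s:decay}

We argue along a sequence of $e^2$-flows with $\Ex\le e$ and $e\to0$, and we omit the index. It suffices to show that the conclusion eventually holds along a subsequence, with $\theta$ and $C$ depending only on $m$ and $n$.

\subsection{Three analytic lemmas}
Let $\xi$ be the frequency variable dual to $y$, and put
\[
N(\xi)=\Big(\sum_{k=1}^m\xi_k^{2\,m!/k}\Big)^{1/(2\,m!)} .
\]
This function is even, smooth away from $0$, and homogeneous of degree $1$ under $\xi_k\mapsto r^k\xi_k$. We also write $N$ for the corresponding Fourier multiplier in $y$. For a distribution $F$ on $\R^{1+m}$, define
\[
\|F\|_*=\inf\{\|f\|_2+\|g\|_2:F=Xf+Ng\}.
\]
Since $|\xi_1|\le N$, we have $\|Xf+Yg\|_*\le\|f\|_2+\|g\|_2$.

Fix $\beta=1/(2Q+2)$. The symbol $\Rem$ denotes any sequence of distributions $Xa_1+Ya_2+a_3$, where the $a_i$ are complex measures with total variations
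\[
\|a_1\|+\|a_2\|=o(e),\qquad\|a_3\|=O(e^{1-\beta}).
\]
This class is preserved by multiplication by a fixed smooth cutoff. A sequence of functions $d$ is \emph{weakly small} if it is supported in $B$ and $d/\sqrt e\to0$ weakly in $L^2$. The following lemmas are proved in Section \ref{s:lemmas}.

\begin{lemma}[From $L^1$ errors to $L^2$ errors]\label{l:upgrade}
Let $F=Xf+Yg$, where $f$ and $g$ are uniformly bounded and weakly small. Suppose also that $F=d+\Rem$, with $d$ weakly small and the measures in $\Rem$ supported in $B$. Then
\begin{equation}\label{e:upgrade}
F=XF_1+YF_2,\qquad \|F_i\|_2^2=o(e),\qquad\|F_i\|_8^8=O(e).
\end{equation}
\end{lemma}

\begin{lemma}[Approximate chain rule]\label{l:chain}
If $\|f\|_2^2+\|f\|_8^8=O(e)$ and $F=Lf$ satisfies \eqref{e:upgrade}, then $\|L(f^2)\|_*=o(\sqrt e)$.
\end{lemma}

\begin{lemma}[Coercivity]\label{l:coercive}
For $f\in L^2$ we have $\|f\|_2\le C(\|Xf\|_*+\|Yf\|_*)$.
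\end{lemma}

\subsection{The equations for $W$}
We consider visits to $B$, and all identities in this subsection hold in $B_{1/2}$. For measures, $O(\cdot)$ refers to total variation. By \textbf{(F2)} and \textbf{(F3)},
\begin{equation}\label{e:mono}
[\varphi(p^{(m)})]=\varphi(u)\,dz+O(e^2)\qquad\text{for each bounded Borel }\varphi,
\end{equation}
and this holds in all of $B$. So the integral of $\min(|p^{(m)}|^2,1)$ over all visits is at most $Ce$. By Lemma \ref{l:visits}, the fast visits have total measure at most $Ce$, and the integral of $|P^{(k)}|^2$ over the slow visits is at most $Ce$.

Split $\rho$ into $\min(\rho,\Le)$ and a remainder of mass at most $e^2$. Since $P^{(k)}$ is bounded on slow visits, Jensen's inequality gives real functions $w_k$ with
\[
[P^{(k)}1_{\rm slow}]=w_k\,dz+O(e^2),\qquad\|w_k\|_2^2\le Ce,\qquad w_{n-m}=0 .
\]

For $s\in\R$ and $k=1,2$, put
\[
\alpha(s)=\frac{s}{s-i},\qquad g_k=\alpha^k-\alpha^{k-1},\qquad W=\alpha(u).
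\]
Then $|W|\le1$ and $\|W\|_{L^2(B)}^2\le e$. Moreover
\[
sg_k(s)=i\alpha(s)^k,\qquad|g_k(s)|\le\frac C{1+|s|},\qquad|g_k'(s)|\le\frac C{1+s^2},
\]
and $g_1'(0)=i$, $g_2'(0)=-i$. We claim that
\begin{equation}\label{e:system}
LW=iw_1+\Rem,\qquad L(W^2)-XW=-iw_1+\Rem .
\end{equation}

To prove this, let $\tau=e^\beta$, and let $\zeta$ be a smooth function equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. We apply \eqref{e:transport} with the weight
\[
h_k=g_k(P)\ \text{ on slow visits},\qquad h_k=g_k(P)\,\zeta\big(P/(\tau V)\big)\ \text{ on fast visits}.
\]
Consider the error
\[
|h_k-g_k(p^{(m)})|+|p^{(m)}h_k-i\alpha(p^{(m)})^k| .
\]
By Lemma \ref{l:visits}(i), it is $O(e^2/\tau)$ on slow visits, and also on the part of the fast visits where $|P|\ge2\tau V$. On the rest it is $O(1)$, because $|p^{(m)}|\le2|P|$ wherever $h_k\ne0$. By Lemma \ref{l:visits}(ii), that remaining part has measure $O(\tau^{1/n}e)$. Together with \eqref{e:mono}, this gives
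\[
[h_k]=(W^k-W^{k-1})\,dz+o(e),\qquad[p^{(m)}h_k]=iW^k\,dz+o(e).
\]

It remains to compute $[\partial_th_k]$. On slow visits, $\partial_th_k=g_k'(0)P'+O(|PP'|)$, which contributes $g_k'(0)w_1\,dz+O(e)$. On a fast visit, $P$ has at most $n$ intervals of monotonicity, so
\[
\int_J|\partial_th_k|\le\frac C{\tau V}\le\frac{C|J|}\tau
\]
by Lemma \ref{l:visits}(i). The fast visits thus contribute $O(e^{1-\beta})$. This proves \eqref{e:system}.

\subsection{The linearized limit}
Pass to a subsequence along which $w_k/\sqrt e\to v_k$ weakly in $L^2(B_{1/2})$, and put $v=v_0$. Since $W\,dz=iw_0\,dz+O(e)$, we also have $W/\sqrt e\to iv$ weakly. Apply \eqref{e:transport} to $P^{(k)}1_{\rm slow}$. The measure under $Y$ is $O(e)$, so $Xv_k=v_{k+1}$. The first equation in \eqref{e:system} gives $Lv=v_1$. Hence
\[
X^{n-m}v=0,\qquad Yv=0 .
\]

In the coordinates $(t,x)$, near the origin, this says that $v=\sum_{k<n-m}t^kb_k(x)$ and $\sum_kt^k\partial_{Y_t}b_k=0$ for all $t$. Equating coefficients in $t$ gives a constant coefficient system for $(b_k)$. Its symbol is injective, because $t\mapsto\langle\xi,Y_t\rangle$ is a non-zero polynomial for every non-zero functional $\xi$ on $\Po_m$. By elliptic regularity, $v$ is smooth and $|v|+|\nabla v|\le C$ on $B_{2r}$, for some $r=r(m,n)\in(0,\frac14)$.

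\subsection{Strong convergence}
Take $\psi\in\mathcal C_c^\infty(B_{2r})$ with $\psi=1$ on $B_r$, and put
\[
f=\psi\,(W-i\sqrt e\,v).
\]
The sequences $f$, $\psi f$, $\psi^2W^2$ and $\psi(w_1-\sqrt e\,v_1)$ are weakly small, and the first three are uniformly bounded. By \eqref{e:system} and $Lv=Xv=v_1$, each of
\[
Lf,\qquad L(\psi f),\qquad L(\psi^2W^2)-X(\psi f)
\]
has the form $d+\Rem$ with $d$ weakly small. For example, the last one equals
\[
-i\psi^2(w_1-\sqrt e\,v_1)+(L\psi^2)W^2-(X\psi^2)(W-i\sqrt e\,v)+\Rem .
\]
By Lemma \ref{l:upgrade}, all three satisfy \eqref{e:upgrade}.

Lemma \ref{l:chain} now gives $\|L(f^2)\|_*=o(\sqrt e)$. Since $\|f^2-\psi^2W^2\|_2=O(e)$, it follows that $\|X(\psi f)\|_*=o(\sqrt e)$. We also have $\|L(\psi f)\|_*=o(\sqrt e)$, and therefore $\|Y(\psi f)\|_*=o(\sqrt e)$. By Lemma \ref{l:coercive},
\[
\|W-i\sqrt e\,v\|_{L^2(B_r)}^2=o(e).
\]

Put $\kappa=\sqrt e\,v(0)$. We have $\min(|u-\kappa|^2,1)\le C|W-\alpha(\kappa)|^2$ and $\alpha(\kappa)=i\kappa+O(e)$. For $2\theta\le r$, the region of the blow-up lies in $B_{2\theta}$, so its excess is at most
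\[
\theta^{-Q}\int_{B_{2\theta}}\min(|u-\kappa|^2,1)\,dz\le C\theta^2e+o(e).
\]
For a small fixed $\theta$ this is eventually less than $e/4$. \qed

\section{Establishing Lemmas \ref{l:upgrade}--\ref{l:coercive}}\label{s:lemmas}

We use two standard facts. In the first, convolution is taken in the group.

\begin{fact}[{\cite{Fol}, \cite[Chapter XIII]{St}}]\label{f:group}
There are kernels $K_1,K_2$, smooth away from $0$ and homogeneous of degree $1-Q$, such that $F=X(F*K_1)+Y(F*K_2)$ for every compactly supported distribution $F$. The operators $f\mapsto(Xf)*K_i$ and $f\mapsto(Yf)*K_i$ are convolutions with kernels that are smooth and homogeneous of degree $-Q$ away from $0$. They are bounded on $L^q$ for $1<q<\infty$, and they are of weak type $(1,1)$.
\end{fact}

Here $K_1$ and $K_2$ are the $X$ and $Y$ derivatives of the fundamental solution of $X^2+Y^2$. For $m=1$ this is the classical theory in the plane.

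\begin{fact}[{\cite{FR}, \cite[Chapter I]{St}}]\label{f:aniso}
For the dilations $\xi_k\mapsto r^k\xi_k$ of $\R^m$ and $1<q<\infty$, the maximal inequality and the Littlewood--Paley inequality hold in $L^q$. A symbol that is homogeneous of degree $0$ and smooth away from $0$ is an $L^q$ multiplier, with norm controlled by finitely many of its derivatives near $\{N=1\}$.
\end{fact}

\subsection{Proof of Lemma \ref{l:upgrade}}
Put $F_i=F*K_i$. From $F=Xf+Yg$ and Fact \ref{f:group} we get $\|F_i\|_8^8=O(e)$. Outside a large fixed box $B'$, the function $F_i$ is obtained from $f$ and $g$ by Hilbert--Schmidt operators, so $\|F_i\|_{L^2(\R^{1+m}\setminus B')}^2=o(e)$.

Inside $B'$, split $F_i$ according to $F=d+a_3+(Xa_1+Ya_2)$. The kernel $K_i$ lies in $L^q_{\rm loc}$ for $q=1+1/Q$. So convolution with $K_i$ is compact from $L^2(B)$ to $L^2(B')$, and
\[
\|d*K_i\|_{L^2(B')}^2=o(e),\qquad \|a_3*K_i\|_{L^q(B')}^q=O(e^{(1-\beta)q})=o(e).
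\]
The third part is a locally integrable function, being the difference of $F_i$ and the first two. Mollify it on the left, apply the weak-type bound, and pass to the limit. We find that it exceeds $s$ in absolute value on a set of measure at most $o(e)/s$.

These three estimates give $\int_{B'}\min(|F_i|^2,M^2)=o(e)$ for each fixed $M$. On the other hand, $\int_{|F_i|>M}|F_i|^2\le M^{-6}\|F_i\|_8^8$. Letting $M\to\infty$ completes the proof. \qed

\subsection{Characteristics}
Take the Fourier transform in $y$. Then $Y$ becomes $i\xi_1$, and $X$ becomes $\partial_t-D$, where $D=\sum_{k<m}\xi_{k+1}\partial_{\xi_k}$. The characteristic of $\partial_t-D$ through $(t,\xi)$ is $s\mapsto(t+s,\xi(s))$, where $\xi_k'=-\xi_{k+1}$ and $\xi_m'=0$. In particular,
\[
\xi_1(s)=\sum_{k=1}^m\xi_k\frac{(-s)^{k-1}}{(k-1)!}.
\]
For a fixed $(t,\xi)$ we abbreviate $\widehat f(t+s,\xi(s))$ to $f(s)$. Let $\Ma f(t,\xi)$ be the Hardy--Littlewood maximal function of $s\mapsto f(s)$ at $s=0$. The characteristic flow preserves measure, so $\|\Ma f\|_2\le C\|f\|_2$.

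\subsection{Proof of Lemma \ref{l:coercive}}
Let $Xf=Xf_1+Ng_1$ and $Yf=Xf_2+Ng_2$, and write $N=N(\xi)$. For $0\le s\le1/N$ we have $N(\xi(s))\le CN$. So, along almost every characteristic, the first equation gives
\[
f(s)=f(0)-f_1(0)+f_1(s)+O(\Ma g_1).
\]
The polynomial $s\mapsto\xi_1(s/N)/N$ has norm comparable to $1$. Hence there is a smooth $\varphi$ supported in $(0,1/N)$ with $\int\xi_1(s)\varphi(s)\,ds=1$, $|\varphi|\le C$ and $|\varphi'|\le CN$. Testing the second equation against $\varphi$ gives
\[
\Big|\int\xi_1(s)f(s)\varphi(s)\,ds\Big|\le C(\Ma f_2+\Ma g_2).
\]
Therefore $|\widehat f\,|\le C(\Ma f_1+\Ma g_1+\Ma f_2+\Ma g_2)$ almost everywhere, and the lemma follows. \qed

\subsection{Proof of Lemma \ref{l:chain}}
The idea is that an approximate solution of $Lf=0$ is concentrated on a set of frequencies that stays away from its own reflection. Two high frequencies of $f$ then cannot produce a low frequency of $f^2$.

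A group dilation lets us assume that $e=1$. So $f$ and the $F_i$ are bounded in $L^2\cap L^8$, and $F_i\to0$ in $L^2$. Put $f_0=f-F_1$ and $g=F_2-iF_1$. Then $Lf_0=Yg$, that is, $f_0'(s)-\xi_1(s)f_0(s)=i\xi_1(s)g(s)$. With $\Phi(\xi,s)=\int_0^s\xi_1(s')\,ds'$, we obtain
\begin{equation}\label{e:duhamel}
f_0(0)=\exp(-\Phi(\xi,s))f_0(s)-i\int_0^s\exp(-\Phi(\xi,s'))\,\xi_1(s')g(s')\,ds' .
\end{equation}

\smallskip\noindent
\textbf{Step 1: a frequency cutoff.}
Fix a large $R$, and define
\[
\mu_l(\xi)=R^{-1}\Phi\big(\xi,lR/N(\xi)\big),\qquad l=1,\dots,m .
\]
These functions are odd and homogeneous of degree $0$, and each of their derivatives is $O(R^{m-1})$ near $\{N=1\}$. As a polynomial in $l$, the quantity $\mu_l$ has degree at most $m$, vanishes at $l=0$, and has a coefficient of size at least $c$. Hence
\begin{equation}\label{e:mu}
\max_l|\mu_l(\xi)|\ge4c_0
\end{equation}
for some $c_0=c_0(m)>0$.

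Let $\chi=\prod_l\chi_0(\mu_l/c_0)$, where $\chi_0:\R\to[0,1]$ is smooth, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$. Both $1-\chi$ and $D\chi$ are supported in $\Xi=\{\max_l\mu_l\ge c_0\}$.

If $\xi\in\Xi$, then $\Phi(\xi,s)\ge c_0R/2$ for all $s$ in a subinterval of $[0,(m+1)R/N]$ of length $cR^{1-m}/N$. Averaging \eqref{e:duhamel} over this subinterval gives
\[
|\widehat{f_0}|\le CR^m\exp(-c_0R/2)\,\Ma f_0+C_R\,\Ma g\qquad\text{on }\R\times\Xi .
\]
Define $f^+$ and $h$ by
\[
\widehat{f^+}=\chi\widehat{f_0},\qquad \widehat h=\frac{i\xi_1\chi}{N}\,\widehat g-\frac{D\chi}{N}\,\widehat{f_0},
\]
so that $Lf^+=Nh$. Since $g\to0$ and $F_1\to0$ in $L^2$, the last estimate shows that $\|f-f^+\|_2+\|h\|_2$ is eventually at most $C'R^C\exp(-cR)$. Here $C'$ depends on the sequence but not on $R$. The three multipliers above are homogeneous of degree $0$, so Fact \ref{f:aniso} bounds the $L^8$ norms of $f^+$ and $h$ by $C'R^C$. By interpolation,
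\begin{equation}\label{e:L4}
\limsup\big(\|f-f^+\|_4+\|h\|_4\big)\le C'R^C\exp(-cR).
\end{equation}

\smallskip\noindent
\textbf{Step 2: separation.}
We claim that
\begin{equation}\label{e:separation}
N(\xi+\xi')\ge cR^{-m}\max(N(\xi),N(\xi'))\qquad\text{for }\xi,\xi'\in\spt\chi .
\end{equation}
By homogeneity we may assume that $N(\xi)=1\ge N(\xi')>0$. On $\spt\chi$ every $\mu_l$ is at most $2c_0$. So \eqref{e:mu} gives an $l$ with $\mu_l(\xi)\le-4c_0$, whereas $\mu_l(-\xi')=-\mu_l(\xi')\ge-2c_0$. The derivative bound for $\mu_l$ forces $|\xi+\xi'|\ge cR^{1-m}$, and \eqref{e:separation} follows.

\smallskip\noindent
\textbf{Step 3: the product.}
Mollification in the variable $x$ of the coordinates $(t,x)$ commutes with $L$ and $N$, and it preserves Fourier supports in $y$. Using it and passing to the limit at the end, we may assume that the product rule applies:
\[
L\big((f^+)^2\big)=2f^+Nh .
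\]
Let $S_k$ be the dilates of a smooth frequency cutoff, with $S_k$ equal to $1$ on $\{N\le2^k\}$ and supported in $\{N\le2^{k+1}\}$. Choose an integer $k_0$ with $2^{k_0}\sim CR^m$. By \eqref{e:separation}, the Fourier transforms of $f^+Nh$ and $(S_{k+k_0}f^+)(S_{k+k_0}Nh)$ agree where $N\sim2^k$. Plancherel's theorem and Fact \ref{f:aniso}, applied for each $t$, give
\begin{align*}
\|N^{-1}(f^+Nh)\|_2^2
&\le C4^{k_0}\sum_k\big\|(S_kf^+)(2^{-k}S_kNh)\big\|_2^2\\
&\le C4^{k_0}\Big\|\sup_k|S_kf^+|\Big\|_4^2\,\Big\|\Big(\sum_k|2^{-k}S_kNh|^2\Big)^{1/2}\Big\|_4^2\\
&\le CR^{2m}\|f^+\|_4^2\|h\|_4^2 .
\end{align*}
In the last line we wrote $2^{-k}S_kN$ as a sum of Littlewood--Paley pieces with geometrically decaying coefficients. Consequently
\[
\|L(f^2)\|_*\le2\|f-f^+\|_4\|f+f^+\|_4+CR^m\|f^+\|_4\|h\|_4 .
\]
By \eqref{e:L4}, the upper limit of the right side is at most $C'R^C\exp(-cR)$. Letting $R\to\infty$ proves the lemma. \qed

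\begin{thebibliography}{99}

\bibitem{BBMT} R. Bongers, P. Bright, C. Marshall and K. Taylor, \emph{Applications of nonlinear projections to rectifiable 1-sets}, arXiv:2608.10253.

\bibitem{DMMPR} G. De Philippis, A. Marchese, A. Merlo, A. Pinamonti and F. Rindler, \emph{On the converse of Pansu's theorem}, arXiv:2211.06081.

\bibitem{DR} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. 184 (2016).

\bibitem{FR} E. B. Fabes and N. M. Rivi\`ere, \emph{Singular integrals with mixed homogeneity}, Studia Math. 27 (1966).

\bibitem{FO} K. F\"assler and T. Orponen, \emph{On restricted families of projections in $\R^3$}, Proc. London Math. Soc. 109 (2014).

\bibitem{Fed} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{Fol} G. B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. 13 (1975).

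\bibitem{G6} S. Gan, S. Guo, L. Guth, T. L. J. Harris, D. Maldague and H. Wang, \emph{On restricted projections to planes in $\R^3$}, arXiv:2207.13844.

\bibitem{GGW} S. Gan, S. Guo and H. Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, Camb. J. Math. 12 (2024).

\bibitem{HKLO} S. Ham, H. Ko, S. Lee and S. Oh, \emph{Remarks on dimension of unions of curves}, arXiv:2208.03272.

\bibitem{H} T. L. J. Harris, \emph{Length of sets under restricted families of projections onto lines}, arXiv:2208.06896.

\bibitem{HJJL} R. Hovila, E. J\"arvenp\"a\"a, M. J\"arvenp\"a\"a and F. Ledrappier, \emph{Besicovitch--Federer projection theorem and geodesic flows on Riemann surfaces}, Geom. Dedicata 161 (2012).

\bibitem{ILPTY} A. Iosevich, Z. Li, E. Palsson, K. Taylor and A. Yavicoli, \emph{Minkowski sums with convex curves without pointwise Fourier decay}, arXiv:2608.28770.

\bibitem{JOP} P.-E. Jabin, F. Otto and B. Perthame, \emph{Line-energy Ginzburg--Landau models: zero-energy states}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 1 (2002).

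\bibitem{JO} S. Jeon and C. Oh, \emph{Positive measure for restricted projections along smooth non-degenerate curves}, arXiv:2608.21822.

\bibitem{LMT} I. {\L}aba, A. McDonald and K. Taylor, \emph{Favard length and generalized projections}, arXiv:2607.28793.

\bibitem{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{O} D. M. Oberlin, \emph{Packing spheres and fractal Strichartz estimates in $\R^d$ for $d\ge3$}, Proc. Amer. Math. Soc. 134 (2006).

\bibitem{ST} K. Simon and K. Taylor, \emph{Dimension and measure of sums of planar sets and curves}, arXiv:1707.01407.

\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{Ta} E. Tasso, \emph{Besicovitch--Federer projection theorem for measures}, arXiv:2511.12636.

\bibitem{W} T. Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. 10 (2000).

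\end{thebibliography}

\end{document}
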